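# Stokes data, free field level lines and Tracy–Widom laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Gaussian free field in the upper half-plane, shifted by a harmonic function with poles of arbitrary orders on the boundary. Our first main result is that the isomonodromic tau-function with these irregular singularities, as a function of the Stokes data, generates the topological types of the level lines. The probability of each type is a Fourier coefficient of the tau-function in cluster coordinates. We then prove a Stokes phenomenon for $\mathrm{SLE}_4$ in every Poincaré rank: the curve escapes along a random Stokes direction, whose law is given by these coefficients. Finally, for every $\kappa>0$, we show that the Tracy–Widom law and the bulk gap probability of random matrix theory, with $\beta=8/\kappa$, are passage probabilities of $\mathrm{SLE}_\kappa$ curves near an irregular singularity.

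## 1 Introduction

At $\kappa=4$, Schramm–Loewner evolution meets the theory of isomonodromic deformations. Building on Kenyon's work on double dimers [Ken14], Dubédat [Dub19] expressed tau-functions of Fuchsian systems with unipotent local monodromies as expectations over the loop ensemble $\mathrm{CLE}_4$. Basok and Chelkak [BC21], with an estimate of Bai and Wan [BW23], showed that their coefficients in the lamination basis give the probabilities of the topological types of the loops. Recently, Desiraju, Korzhenkova and Peltola [DKP26] constructed $\mathrm{SLE}_4$ local martingales from systems with double poles. They asked what irregular singularities mean for the random curves, and whether the Stokes phenomenon has a stochastic counterpart.

We answer both questions for singularities of arbitrary Poincaré rank on the boundary. An irregular singularity emits and absorbs infinitely many level lines along its Stokes directions, and the Stokes data are the weights of the lines joining these directions (Theorem 1.1). A single curve selects one Stokes direction at random (Theorem 1.3). In low rank, the resulting probabilities are the universal laws of random matrix theory, and this persists for every $\kappa$ (Corollary 1.2 and Theorem 1.4).

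### 1.1 Level lines and Schramm–Loewner evolution

We normalize the Gaussian free field (GFF) in the upper half-plane $\mathbb H$ to have covariance $\log|z-\bar w|-\log|z-w|$. Suppose that its boundary values are piecewise constant in $\pi\mathbb Z$, with jumps of size $\pi$. Its *level lines* are then disjoint simple curves of $\mathrm{SLE}_4$ type that pair the jumps. The field has two consecutive values in $\pi\mathbb Z$ on the two sides of each line [SS13, WW17].

Let $g_t$ solve the Loewner equation $\partial_tg_t=2/(g_t-W_t)$, with hulls $K_t$. For a real polynomial $Q$, let $Q_t$ be the polynomial part of $Q\circ g_t^{-1}$ at infinity. We define *irregular $\mathrm{SLE}_\kappa$* with potential $Q$, started at $x\in\mathbb R$, by
$$dW_t=\sqrt\kappa\,dB_t+2Q_t'(W_t)\,dt,\qquad W_0=x.\tag{1.1}$$
The drift is bounded until the time $T_\rho$ at which the hull leaves the disc $B_\rho=\{|z|<\rho\}$. By Girsanov's theorem, the hulls are therefore generated by a curve $\eta$ up to the lifetime $\lim_{\rho\to\infty}T_\rho$. It is a level line, or for $\kappa\ne4$ a flow line, of a GFF shifted by a multiple of $\operatorname{Im}Q$ (Section 4.1).

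### 1.2 Stokes data and tau-functions

Let $d\Phi$ be a real rational differential whose poles lie in $\mathbb R\cup\{\infty\}$. We assume that the residues $m_p$ are integers, equal to $\pm1$ at simple poles. Choose the primitive $\Phi$ in $\mathbb H$ so that $\varphi=\operatorname{Im}\Phi$ has boundary values in $\pi\mathbb Z$. For each pole $p$, fix a Möbius automorphism $\zeta_p$ of $\mathbb H$ vanishing at $p$.

A pole of order $r+1\ge2$ has $r+1$ *Stokes directions* $\arg\zeta_p=\pi j/r$, $0\le j\le r$. We regard the simple poles and the Stokes directions, in their cyclic order, as the vertices of a polygon, and we assume that there are at least three. A vertex $a$ is a *source*, with $\sigma_a=+1$, if $\operatorname{Re}\Phi\to-\infty$ there. Otherwise it is a *sink*, with $\sigma_a=-1$. A side joining directions $j$ and $j+1$ of one pole is *ideal*. All other sides and all diagonals are called *chords*.

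A *lamination* $L$ assigns multiplicities $n_e\in\mathbb Z_{\ge0}$ to the chords, so that no two chords in its support cross and
$$\sum_{a\text{ at }p}\sigma_a\sum_{e\ni a}n_e=m_p\qquad\text{for every pole }p.\tag{1.2}$$
We write $|L|=\sum n_e$. We call $L$ *orientable* if every chord in its support joins a source to a sink.

The space $\mathcal S$ of *Stokes data* consists of families $v=(v_a)$ of nonzero vectors in $\mathbb C^2$ with $\det(v_a,v_b)=1$ for each ideal side with source $a$ and sink $b$. Orient each chord $e=(a,b)$, from source to sink when possible, and put
$$X_e=\det(v_a,v_b),\qquad X^L=\prod_eX_e^{n_e}.$$

These data describe an $\mathfrak{sl}_2$ system on the sphere with formal exponents $\pm\Phi/2$. The vector $v_a$ is its subdominant solution at the vertex $a$ and in the mirror direction, so the $X_e$ are Wronskians. We denote by $\tau(v)$ the Jimbo–Miwa–Ueno tau-function of this system [JMU81], divided by that of the diagonal system. It is defined, with its normalization, by the Fredholm series (2.2).

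### 1.3 Earlier work

For finitely many boundary jumps, the connection probabilities of level lines were computed by Peltola and Wu [PW19], Liu and Wu [LW21], and Karrila, Peltola and Schoug [KPS26]. Their formula is our starting point. Logarithmic singularities in the bulk and annular domains are treated in [LLW26, HLW26]. These works do not involve irregular singularities.

The functions $X^L$ are cluster monomials in the sense of Fock and Goncharov [FG06]; see [CMR17] for their role at irregular singularities. Expansions of tau-functions in Fock–Goncharov coordinates are studied in [CLT20], without a probabilistic interpretation.

For general $\beta$, the edge and bulk limits of random matrices are described by the diffusions of Ramírez, Rider and Virág [RRV11] and of Valkó and Virág [VV09]. The associated edge equation of Bloemendal and Virág [BV13] is known to be a confluent Belavin–Polyakov–Zamolodchikov (BPZ) equation [Rum15]. We have not found in the literature the identification of these diffusions with Loewner evolutions.

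### 1.4 Summary of main results

#### 1.4.1 The tau-function generates the level lines

Remove from $\mathbb H$ the half-discs $\{|\zeta_p|\le\varepsilon\}$ around the multiple poles, and call the remaining domain $D_\varepsilon$. Consider the GFF in $D_\varepsilon$ whose boundary values are those of $\varphi$, rounded to the nearest multiple of $\pi$.

For small $\varepsilon$, the function $\varphi$ has $r+1$ intervals of monotonicity on the semicircle around a pole of order $r+1$, one for each Stokes direction. The jumps thus fall into *blocks* indexed by the vertices; a simple pole is a block with one jump. The number of level lines along an ideal side diverges as $\varepsilon\to0$. Counting the lines along the chords gives a random orientable lamination $L_\varepsilon$.

**Theorem 1.1.** *There are real numbers $c_L$, satisfying $|c_L|\le C_\varrho\,\varrho^{-|L|}$ for every $\varrho>0$, with the following properties.*

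1. *For all $v\in\mathcal S$,*
$$\tau(v)=\sum_Lc_L\,X^L(v).$$
2. *If $L$ is orientable, then $\mathbb P[L_\varepsilon=L]\to c_L$ as $\varepsilon\to0$, and these limits sum to one. For every $L$, the number $|c_L|$ is the limit of the ratio in (3.1) between the multiple $\mathrm{SLE}_4$ partition function of type $L$ and the partition function of the field.*
3. *Let $\mathcal T$ be a triangulation of the polygon containing the support of $L$. In the coordinates $X_e$, where $e$ runs over the chords of $\mathcal T$,*
$$c_L=\oint_{|X_e|=1}\frac{\tau}{X^L}\prod_e\frac{dX_e}{2\pi\mathrm i\,X_e}.\tag{1.3}$$

The following two cases correspond to the Painlevé II and Painlevé III equations.

**Corollary 1.2.** *The following hold in the limit $\varepsilon\to0$.*

1. *Let $\Phi=z^3/3-\lambda z$. The number of level lines from $-\infty$ to $+\infty$ has the law of the number of points of the Airy process in $(\lambda,\infty)$. In particular, the probability that there is no such line is the Tracy–Widom distribution function $F_2(\lambda)$.*
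2. *Let $\Phi=\omega(z-1/z)-m\log z$, with $\omega>0$ and $m\in\mathbb Z_{\ge0}$. The number of level lines from $0+$ to $+\infty$ has the law of $\#\{i:\lambda_i-i\ge m\}$, where $(\lambda_i)$ is a Poissonized Plancherel partition of mean size $\omega^2$.*

#### 1.4.2 The Stokes phenomenon for $\mathrm{SLE}_4$

The next result involves no cutoff.

**Theorem 1.3.** *Let $\eta$ be irregular $\mathrm{SLE}_4$ started at $x$, with a potential $Q$ of degree $r\ge1$. Almost surely, the limit $\Theta=\lim_{\rho\to\infty}\arg\eta(T_\rho)$ exists and is a sink, that is, a multiple of $\pi/r$ along which $\operatorname{Re}Q\to+\infty$. Moreover,*
$$\mathbb P[\Theta=\theta]=\sum_Lc_L,\tag{1.4}$$
*where the $c_L$ are the coefficients (1.3) for $\Phi=Q+\log(z-x)$, and the sum is over the orientable laminations joining $x$ to the direction $\theta$.*

By the Markov property, the sums (1.4), evaluated at $(W_t,Q_t)$, are bounded martingales. This gives a probabilistic meaning to observables of the kind constructed in [DKP26].

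#### 1.4.3 Random matrix laws for every $\kappa$

Let $F_{\beta,w}$ be the spiked Tracy–Widom distribution function of [BV13]. It converges to the Tracy–Widom distribution function $F_\beta$ as $w\to\infty$. The process $\mathrm{Sine}_\beta$ is normalized to have density $1/2\pi$.

**Theorem 1.4.** *Let $\kappa>0$ and $\beta=8/\kappa$.*

1. *Consider irregular $\mathrm{SLE}_\kappa$ with $Q=z^3/3-\lambda z$. Almost surely, either the curve stays in a horizontal strip and $W\to+\infty$ in finite time, or $t^{-1/2}K_t$ converges in the Carathéodory sense to a segment at angle $2\pi/3$. The second event has probability $F_{\beta,-x}(\lambda)$, which tends to $F_\beta(\lambda)$ as $x\to-\infty$.*
2. *Let $\mu,y>0$. Consider the potential $Q=\mu z$ with a force point of weight $\kappa-4$ at $\mathrm iy$:*
$$dW_t=\sqrt\kappa\,dB_t+\Big(2\mu+(\kappa-4)\operatorname{Re}\frac1{W_t-g_t(\mathrm iy)}\Big)dt,\qquad W_0=x.$$
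*Say that the curve passes to the left of $\mathrm iy$ if $\arg(g_t(\mathrm iy)-W_t)\to0$ at the swallowing time of $\mathrm iy$, which may be infinite. As $x\to-\infty$, the probability of this event converges to the probability that $\mathrm{Sine}_\beta$ has no point in $[0,2\mu y]$.*

Thus the orthogonal, unitary and symplectic ensembles correspond to $\kappa=8$, $4$ and $2$.

## 2 The tau-function and its Stokes data

In this section we define $\tau$, identify it with the isomonodromic tau-function, and explain how to extract its coefficients. The series (2.2) is invariant under Möbius maps and under adding a constant to $\Phi$. Until Section 3.4, we therefore assume that $\infty$ is not a pole and that $\Phi(\infty)=0$.

### 2.1 A Fredholm series

Around each pole $p$, draw four small concentric circles in the coordinate $\zeta_p$, and give them alternating signs. If $p$ has order $r+1$, draw inside these circles the boundaries $C_1,\dots,C_{r-1}$ of the sectors
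$$\{|\zeta_p|<\delta_j,\ |\arg\zeta_p|<\pi j/r\},\qquad\delta_1<\dots<\delta_{r-1}.$$
Give $C_j$ the sign of direction $j$. All contours are positively oriented, and they meet only at the poles.

Let $e_+,e_-$ be the standard basis of $\mathbb C^2$, and define $E_\pm$ by $E_\pm e_\mp=e_\pm$ and $E_\pm e_\pm=0$. To a contour $C$ of sign $\pm$, attach a parameter $s_C\in\mathbb C$ and the matrix $\mathsf g_C=1+s_CE_\pm$. Put
$$v_a=\mathsf g_{C^1}\cdots\mathsf g_{C^k}\,e_{\sigma_a},\tag{2.1}$$
where $C^1,\dots,C^k$ are the contours surrounding $a$, from the outermost to the innermost. Direction $j$ is surrounded by the four circles and by the $C_i$ with $i>j$.

At each multiple pole, we then have $v_{j-1}=v_{j+1}+s_{C_j}v_j$, and $v\in\mathcal S$. Conversely, given $v\in\mathcal S$, this recursion determines the $s_{C_j}$. Every element of $\mathrm{SL}_2(\mathbb C)$ is a product of four alternating elementary matrices, with locally bounded parameters. Hence every $v\in\mathcal S$ has the form (2.1), with $s$ bounded when $v$ ranges over a compact set.

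On the contours of sign $\pm$, let $d\mu_\pm(u)=s_C\,e^{\pm\Phi(u)}\,du/2\pi\mathrm i$. These densities vanish to infinite order at the poles. Define
$$\tau=\sum_{n\ge0}\frac1{n!^2}\int\det\Big[\frac1{u_i-u_j'}\Big]_{i,j=1}^2\ \prod_{i=1}^nd\mu_+(u_i)\,d\mu_-(u_i'),\tag{2.2}$$
where the determinant, which is squared, has size $n$. By the Andréief identity and Hadamard's inequality, the $n$-th term is bounded by
$$\frac1{n!}\Big(\iint\frac{d|\mu_+|(u)\,d|\mu_-|(u')}{|u-u'|^2}\Big)^n.\tag{2.3}$$
The proof of Theorem 1.1 will show that $\tau$ depends on $s$ only through $v$.

### 2.2 Isomonodromy

The following is a standard application of the theory of integrable operators [IIKS90, BeC12]. We include the computation to fix conventions. Let $\mathsf D=\operatorname{diag}(1,-1)$.

**Proposition 2.1.** *If $\tau\ne0$, there is a rational $\mathfrak{sl}_2$ system with formal exponent $\Phi\mathsf D/2$ and subdominant solutions $v_a$. As the poles and the polar parts of $\Phi$ vary at fixed $s$, the form $d\log\tau$ is the Jimbo–Miwa–Ueno form of this system minus that of the diagonal system.*

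*Proof.* Let $\mathcal K$ be the operator with kernel $1/(u-u')$ between contours of opposite signs, and kernel zero otherwise, acting with respect to $\mu_\pm$. Its two nonzero blocks $A,B$ are Hilbert–Schmidt, and (2.2) is the Fredholm expansion of $\det(1-AB)$.

If $\tau\neq0$, then [IIKS90] gives a bounded matrix $Y$, holomorphic off the contours, with
$$Y(\infty)=1,\qquad Y_{\rm in}=Y_{\rm out}\,(1+s_Ce^{\pm\Phi}E_\pm).$$
With $M=Y^{-1}Y'$, the diagonal of the kernel of $\mathcal K(1+\mathcal K)^{-1}$ equals $M_{21}$ on the positive contours and $M_{12}$ on the negative ones.

The jumps are trivial to infinite order at each pole, so $Y$ has an asymptotic power series there. The matrix $\Psi=Ye^{\Phi\mathsf D/2}$ has the constant jumps $\mathsf g_C$. Hence $\Psi'\Psi^{-1}$ is rational. By (2.1), the subdominant column $\Psi e_{\sigma_a}$ at $a$ is the exterior solution applied to $v_a$.

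A variation $\delta\Phi$ is a rational function vanishing at infinity. Moving the contours with the poles contributes nothing, by Cauchy's theorem. Thus
$$\delta\log\tau=\int M_{21}\,\delta\Phi\,d\mu_+-\int M_{12}\,\delta\Phi\,d\mu_-.$$
The jump relation for $Y$ gives
$$M_{11}(z)=\int\frac{M_{21}\,d\mu_+(u)}{z-u}-\int\frac{M_{12}\,d\mu_-(u)}{z-u}.$$
Since $\delta\Phi(u)=-\sum_p\operatorname{res}_{z=p}\delta\Phi(z)/(z-u)$, we obtain
$$\delta\log\tau=-\sum_p\operatorname{res}_p\operatorname{Tr}\big(Y^{-1}Y'\,\delta\Phi\,\mathsf D/2\big).\tag{2.4}$$
The Jimbo–Miwa–Ueno form is $-\sum_p\operatorname{res}_p\operatorname{Tr}(\hat Y_p^{-1}\hat Y_p'\,\delta\Phi_p\,\mathsf D/2)$, where $\Phi_p$ is the singular part of $\Phi$ at $p$ and $\hat Y_p=Ye^{(\Phi-\Phi_p)\mathsf D/2}$. Subtracting its value for $Y=1$ gives (2.4). ∎

### 2.3 Cluster coordinates

Fix a triangulation $\mathcal T$. Any nonzero values of $X_e$, for the chords $e$ of $\mathcal T$, determine $v\in\mathcal S$ up to $\mathrm{SL}_2(\mathbb C)$. Indeed, one fixes the two vectors on one edge and solves triangle by triangle; the solution is holomorphic in the $X_e$.

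The next lemma is a case of the proper Laurent monomial property [CL12]. We give a direct proof.

**Lemma 2.2.** *If the support of $L$ is not contained in $\mathcal T$, then $X^L$ is a Laurent polynomial in these coordinates, and each of its monomials has a negative exponent.*

*Proof.* For a side or diagonal $e$, let $\nu(e)\ge0$ be the number of chords of $L$ crossing it, counted with multiplicity. Give the monomial $\prod X_e^{k_e}$ the weight $\sum k_e\nu(e)$.

Let $\gamma\notin\mathcal T$ be a diagonal, and let $e\in\mathcal T$ be the first diagonal that it crosses. They span a quadrilateral with opposite sides $f_1,f_3$ and $f_2,f_4$. Here $f_1,f_2\in\mathcal T$, and $f_3,f_4$ cross fewer diagonals of $\mathcal T$ than $\gamma$ does. The Plücker relation reads
$$X_\gamma=(\pm X_{f_1}X_{f_3}\pm X_{f_2}X_{f_4})/X_e.$$
A chord crossing $k$ of two opposite sides of a quadrilateral crosses at least $k$ of its diagonals. Therefore $\nu(f_1)+\nu(f_3)-\nu(e)\le\nu(\gamma)$, and likewise for $f_2,f_4$. Both inequalities are strict if $\gamma$ belongs to $L$, because $\gamma$ crosses $e$ and none of the four sides.

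By induction, the monomials of $X_\gamma$ have weight at most $\nu(\gamma)$, with strict inequality if $\gamma$ belongs to $L$ but not to $\mathcal T$. Since $\nu$ vanishes on the support of $L$, every monomial of $X^L$ has negative weight. ∎

It follows that (1.3) extracts the coefficient of $X^L$ from any finite linear combination of the functions $X^{L'}$.

## 3 Level lines and confluence

We first write the generating function of finitely many level lines as a series of the form (2.2). We then let the jumps merge into the poles.

### 3.1 Finitely many level lines

For $\xi_1<\dots<\xi_{2N}$ and $\sigma\in\{\pm1\}^{2N}$, let
$$\mathcal U_\sigma=\prod_{i<j}(\xi_j-\xi_i)^{\sigma_i\sigma_j/2}.$$
For a planar pairing $\alpha$ of these points, let $\mathcal Z_\alpha>0$ be the pure partition function of multiple $\mathrm{SLE}_4$ [PW19]. Write $\alpha\sim\sigma$ if each pair of $\alpha$ has opposite signs.

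We use the following result of [PW19] and [LW21, Section 4]; see also [KPS26]. If $\sum\sigma_i=0$, the level lines of the GFF with mean $\sum\sigma_i\arg(z-\xi_i)$ form a pairing $\alpha\sim\sigma$, and each such pairing has probability
$$\mathcal Z_\alpha/\mathcal U_\sigma.\tag{3.1}$$
The references place infinity on an interval where the boundary value is minimal. The general case follows by Möbius covariance.

For vectors $v_i\in\mathbb C^2$, define the multilinear function
$$G(v)=\sum_\alpha\mathcal Z_\alpha\prod_{\{i,j\}\in\alpha,\ i\text{ odd}}\det(v_i,v_j).$$
Put $\mathcal V_\sigma=(-1)^{\#\{i\text{ odd}:\,\sigma_i=-1\}}\,\mathcal U_\sigma$ and $e_\sigma=(e_{\sigma_i})_i$. The probabilities (3.1) sum to one. Hence $G(e_\sigma)=\mathcal V_\sigma$ if $\sum\sigma_i=0$, while $G(e_\sigma)=0$ otherwise.

The next lemma is a Ward identity for the screening currents of the $c=1$ Coulomb gas.

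**Lemma 3.1.** *Let $\sum\sigma_i=0$ and $\Phi=\sum\sigma_i\log(z-\xi_i)$. Take finitely many disjoint, positively oriented contours with signs and parameters $s_C$. A contour may pass through $\xi_i$ only if its sign is $\sigma_i$. If the $v_i$ are given by (2.1), then the series (2.2) equals $G(v)/\mathcal V_\sigma$.*

*Proof.* For any $\sigma'\in\{\pm1\}^{2N}$ and variables $u_k$ with signs $\epsilon_k$, put
$$I(\sigma';u)=\mathcal V_{\sigma'}\prod_{k,i}(u_k-\xi_i)^{\epsilon_k\sigma'_i}\prod_{k<l}(u_k-u_l)^{2\epsilon_k\epsilon_l}.$$
By Cauchy's determinant formula, $\mathcal V_\sigma$ times (2.2) equals
$$\sum_{(n_C)}\ \prod_C\frac{s_C^{n_C}}{n_C!}\oint I(\sigma;u)\prod_k\frac{du_k}{2\pi\mathrm i}.$$
Here $n_C$ variables lie on $C$ and carry its sign, and the sum is restricted by $\sum\epsilon_k=0$.

We integrate over the contours from the inside out. Let $u_1$ lie on an innermost remaining contour. The only poles inside it are simple poles at the points $\xi_i$ with $\sigma'_i=-\epsilon_1$. Let $\sigma''$ be $\sigma'$ with the $i$-th sign reversed. Then
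$$\mathcal V_{\sigma'}\prod_{j\ne i}(\xi_i-\xi_j)^{\epsilon_1\sigma'_j}=\mathcal V_{\sigma''},$$
because the product has sign $(-1)^i$. So the residue at $\xi_i$ is $I(\sigma'';u_2,u_3,\dots)$.

Each integration therefore acts on $\bigotimes_ie_{\sigma'_i}$ as the sum of the operators $E_{\epsilon_1}$ at the enclosed points. Summing over $n_C$ exponentiates this action, and applies $\mathsf g_C$ at every enclosed point. The restriction $\sum\epsilon_k=0$ retains exactly the final sign sequences with sum zero. By multilinearity, the result is $G(v)$. ∎

### 3.2 The confluence limit

Let $\Omega_\varepsilon$ be the sphere with the discs $\{|\zeta_p|\le\varepsilon\}$ around the multiple poles removed. Let $f_\varepsilon:D_\varepsilon\to\mathbb H$ be conformal, with $f_\varepsilon(z)=z+O(1/z)$ at infinity, and extend it to $\Omega_\varepsilon$ by reflection. Let $\xi_i$ be the images of the jumps.

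By the Cauchy–Riemann equations, the boundary value changes by $-\pi\sigma_a$ at each jump of block $a$, when $\partial D_\varepsilon$ is traversed positively. Give these jumps the sign $\sigma_a$. The mean of the field is then $\operatorname{Im}\Phi_\varepsilon$, where
$$\Phi_\varepsilon=\sum_i\sigma_i\log(f_\varepsilon-\xi_i).$$

The map $f_\varepsilon$ sends the parts of our contours in $\overline{\Omega_\varepsilon}$ to disjoint closed contours. Let $\tau_\varepsilon$ be the series of Lemma 3.1 for these contours. The image of $C_j$ crosses the real line inside block $j$, and $\mathsf g_{C_j}$ fixes the basis vector of that block. So all points of block $a$ receive the same vector $v_a$.

Pairings with a pair inside one block thus contribute zero to $G$. Any other pairing is determined by the numbers of pairs between the blocks. The signs of the jumps at $p$ sum to $m_p$, so the numbers along the chords satisfy (1.2), and they determine the numbers along the ideal sides. For a fixed lamination, the latter are positive when $\varepsilon$ is small. Ideal sides have weight one, and Lemma 3.1 gives the finite expansion
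$$\tau_\varepsilon=\sum_Lc_L^\varepsilon\,X^L(v),\qquad c^\varepsilon_L=\pm\,\mathcal Z_\alpha/\mathcal U_\sigma,\tag{3.2}$$
where $\alpha$ is the pairing of type $L$. If $L$ is orientable, the sign is positive, and $c_L^\varepsilon=\mathbb P[L_\varepsilon=L]$ by (3.1).

**Lemma 3.2.** *As $\varepsilon\to0$, we have $\tau_\varepsilon\to\tau$, and $\tau_\varepsilon$ is bounded uniformly in $\varepsilon$ for bounded $s$.*

*Proof.* Put $H_\varepsilon=\Phi_\varepsilon-\Phi$. Its imaginary part vanishes on the real part of the boundary, and is bounded by $\pi/2$ because of the rounding. By reflection, $e^{H_\varepsilon}$ is a holomorphic function with positive real part on $\Omega_\varepsilon$. So $H_\varepsilon$ is single-valued there, and
$$|\operatorname{Im}H_\varepsilon|\le\pi/2,\qquad H_\varepsilon(\infty)=0,\qquad|H_\varepsilon'(z)|\le C/\operatorname{dist}(z,\partial\Omega_\varepsilon).\tag{3.3}$$
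Subsequential limits have removable singularities at the poles. Hence $H_\varepsilon\to0$ locally uniformly away from the multiple poles. Similarly, $f_\varepsilon(z)\to z$.

Written in the original coordinate, the integrands of $\tau_\varepsilon$ therefore converge pointwise to those of $\tau$. By (2.3) and dominated convergence, it suffices to prove two bounds, uniformly in $\varepsilon$:
$$\frac{|f_\varepsilon'(u)f_\varepsilon'(u')|}{|f_\varepsilon(u)-f_\varepsilon(u')|^2}\le\frac C{|u-u'|^2},\qquad\big|e^{\sigma_j\Phi_\varepsilon(u)}\big|\le Ce^{-c|\zeta_p(u)|^{-r}}.\tag{3.4}$$
The first is needed for $u,u'$ on contours of opposite signs, and the second for $u$ on the rays of $C_j$. Only a neighbourhood of a multiple pole $p$ needs attention. We write $\zeta=\zeta_p$.

Near $p$, we have $f_\varepsilon=F_\varepsilon(\zeta+\varepsilon^2/\zeta)$. By reflection, $F_\varepsilon$ is univalent in a fixed disc, and it converges there to $\zeta_p^{-1}$. Thus $|f'_\varepsilon|\le C$, and
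$$|f_\varepsilon(u)-f_\varepsilon(u')|\ge c\,|\zeta-\zeta'|\,\big|1-\varepsilon^2/(\zeta\zeta')\big|.$$
On the rays of two different contours, $\arg(\zeta\zeta')$ is a nonzero multiple of $\pi/r$ modulo $2\pi$. This proves the first bound.

In the sector $|\arg\zeta-\pi j/r|<\pi/4r$ near $p$, we have $\sigma_j\operatorname{Re}\Phi\le-c|\zeta|^{-r}$. Integrating (3.3) radially gives
$$\sigma_j\operatorname{Re}\Phi_\varepsilon\le-c|\zeta|^{-r}+C\log\frac1{|\zeta|-\varepsilon}.\tag{3.5}$$
This proves the second bound for $|\zeta|\ge2\varepsilon$.

On the arc $|\zeta|=\varepsilon$ of the sector, $e^{\sigma_j\Phi_\varepsilon}$ is real, and it has zeros but no poles. It therefore extends holomorphically across the arc by reflection. The logarithm of its modulus is subharmonic, and the singularity in (3.5) is integrable. Averaging over discs of radius $c\varepsilon$ gives the upper bound $-c\varepsilon^{-r}+C\log(1/\varepsilon)$ on the part of the ray with $\varepsilon\le|\zeta|\le2\varepsilon$. The lower half-plane is symmetric. ∎

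### 3.3 Proof of Theorem 1.1

Let $\mathcal T$ contain the support of $L$. By (3.2) and Lemma 2.2, $c^\varepsilon_L$ is given by (1.3) with $\tau_\varepsilon$ in place of $\tau$, on any torus $|X_e|=\varrho$. On such a torus, $v$ and $s$ can be chosen bounded. There are finitely many triangulations, so Lemma 3.2 gives
$$|c_L^\varepsilon|\le C_\varrho\,\varrho^{-|L|}\qquad\text{uniformly in }\varepsilon\text{ and }L.$$
Since $\tau_\varepsilon$ is a function of $v$ alone, so is its limit $\tau$. Dominated convergence shows that $c^\varepsilon_L\to c_L$, where $c_L$ is given by (1.3).

The number of laminations with $|L|=n$ grows polynomially in $n$. We may therefore pass to the limit in (3.2), and in the identity $\sum_L\mathbb P[L_\varepsilon=L]=1$. This proves all three assertions. ∎

### 3.4 Proof of Corollary 1.2

In both cases the polygon is a quadrilateral. One diagonal joins the two sources and the other joins the two sinks. Summing (1.2) over the poles shows that the diagonals have equal multiplicities. Since they cross, neither occurs, and all laminations are orientable.

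(1) Set $s=0$ on the circles. Two contours remain, with parameters $s_+$ and $s_-$. By (2.1), the side from $-\infty$ to $+\infty$ has weight $X=1+s_+s_-$. Theorem 1.1 says that $\tau=\mathbb E[X^N]$, where $N$ has the limiting law of the number of lines.

The two contours run upwards, with asymptotic directions $\pm\pi/3$ and $\pm2\pi/3$. Deform them so that $\operatorname{Re}u>0>\operatorname{Re}u'$, and insert
$$\frac1{u-u'}=\int_0^\infty e^{-y(u-u')}\,dy$$
in (2.2). The Andréief identity and the contour integral for the Airy function give $\tau=\det(1+s_+s_-K^2)$, where $K$ has kernel $\operatorname{Ai}(\lambda+y+y')$ on $L^2(0,\infty)$. The operator $K^2$ is the Airy kernel on $(\lambda,\infty)$ [TW94]. Hence $\tau$ is also the generating function, at $X$, of the number of Airy points there.

(2) Keep only two circles around $0$, with the positive one outside. By (2.1), the side from $0+$ to $+\infty$ has weight $1+s_+s_-$, and the side from $-\infty$ to $0-$ has weight $1$.

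Expanding $1/(u-u')$ in a geometric series gives $\tau=\det(1+s_+s_-K^2)$, where $K_{kl}=J_{m+k+l+1}(2\omega)$ for $k,l\ge0$. Now $K^2$ is the discrete Bessel kernel on $\{m,m+1,\dots\}$. This is the correlation kernel of $\{\lambda_i-i\}$ by [BOO00, Joh01]. ∎

## 4 Irregular SLE

We first check that (1.1) is the curve coupled with the shifted field. We then prove Theorems 1.3 and 1.4.

### 4.1 Coupling with the free field

Differentiating $Q\circ g_t^{-1}$ in time and taking the polynomial part gives
$$\partial_tQ_t(w)=-2\,\frac{Q_t'(w)-Q_t'(W_t)}{w-W_t}.\tag{4.1}$$
With $Z_t=g_t(z)-W_t$, it follows that $d[Q_t(g_t(z))]=2Q_t'(W_t)\,dt/Z_t$. Put $\chi=2/\sqrt\kappa-\sqrt\kappa/2$. By Itô's formula,
$$\mathfrak h_t(z)=\frac2{\sqrt\kappa}\operatorname{Im}\big(Q_t(g_t(z))+\log Z_t\big)+\chi\arg g_t'(z)$$
satisfies $d\mathfrak h_t(z)=-2\operatorname{Im}(1/Z_t)\,dB_t$. This is the identity that couples a Loewner chain with a GFF of mean $\pm\mathfrak h_0$ as a level line or flow line [Dub09, SS13, MS16].

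### 4.2 The Stokes phenomenon

We now take $\kappa=4$ and translate so that $x=0$. For large $\rho$, put $R=\rho^{r+2}$ and $D=\mathbb H\cap B_R$. This is the domain $D_{1/R}$ for $\Phi=Q+\log z$. Let $\eta^R$ be the level line from $0$ in $D$. The map $f(z)=z/(1+z^2/R^2)$ sends $D$ conformally onto $\mathbb H$.

As in (3.3), the mean of the field is $\operatorname{Im}(Q+\log z+H)$, where $H$ is holomorphic in $B_R$, with $|\operatorname{Im}H|\le\pi/2$ and $H(0)=0$. In any uniformization of $D$, the driving function of $\eta^R$ satisfies [WW17]
$$dW_t=2\,dB_t+b_t\,dt,\qquad b_t=2\sum_i\frac{\sigma_i}{W_t-V^i_t}.\tag{4.2}$$
Here the $V^i_t$ are the finite images of the $O(R^r)$ jumps on the semicircle.

**Lemma 4.1.** *The curves $f(\eta^R)$ and $\eta$ can be coupled to agree until they leave $B_{2\rho}$, with probability $1-O(1/\rho)$.*

*Proof.* Use the uniformization $f$, and put $\tilde\Phi(w)=\sum_i\sigma_i\log(1-w/V^i_0)$. Up to a real constant,
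$$\tilde\Phi(f(z))=Q(z)+H(z)+\log(z/f(z)).$$
Since $H(z)=O(|z|/R)$ on $B_{R/2}$, we get $\tilde\Phi'-Q'=O(\rho^{-2})$ on the circle $|w|=20\rho$.

While the hull is in $B_{2\rho}$, the drifts in (1.1) and (4.2) both have the form
$$\frac1{\pi\mathrm i}\oint_{|w|=20\rho}\frac{F'(w)\,dw}{g_t(w)-W_t},$$
with $F=Q$ and $F=\tilde\Phi$ respectively. On this circle, $|g_t(w)-W_t|\ge10\rho$, so the drifts differ by $O(\rho^{-2})$. The exit time is $O(\rho^2)$. By Girsanov's theorem the relative entropy is $O(\rho^{-2})$, and Pinsker's inequality concludes. ∎

A *record time* is the first time at which $|f(\eta^R)|$ reaches some given value in $[\rho,2\rho]$.

**Lemma 4.2.** *With probability $1-O(1/\rho)$, there is a sink $\theta$ such that $\eta^R$ ends in the block of $\theta$, and $\arg\eta^R(t)=\theta+o(1)$ at all record times. The error term is deterministic.*

*Proof.* Write $\Lambda=\log^2R$ and $D^t=D\setminus\eta^R[0,t]$. Fix a small $\delta>0$, depending only on $r$. For $0\le k<r$, let
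$$\vartheta_k=(k+\tfrac12)\pi/r,\qquad y_k=Re^{\mathrm i\vartheta_k},\qquad z_k=(1-\delta)y_k.$$
The idea is to compare $Q$ at the tip of the curve with a real process that rarely decreases. We exclude finitely many events, each of probability $O(1/\rho)$.

*Step 1: two martingales.* For each $k$, uniformize $D$ by the map sending $0$ to $0$ and $y_k$ to $\infty$, with derivative $1$ at $0$. Let $G_t:D^t\to\mathbb H$ be its composition with the Loewner map, and let $Z_t=G_t(z)-W_t$. Define
$$\Psi_t(z)=\log Z_t+\sum_i\sigma_i\log(G_t(z)-V_t^i)+c_*,\qquad U_t=\sum_i\sigma_i\log|W_t-V^i_t|+\operatorname{Re}c_*,$$
where the constant $c_*$ is chosen so that $\Psi_0=Q+\log z+H$. Then $U_0=Q(0)$. Itô's formula and (4.2) give
$$d\Psi_t(z)=-\frac{2\,dB_t}{Z_t},\qquad dU_t=b_t\,dB_t+\tfrac12b_t^2\,dt.\tag{4.3}$$
So $e^{-U_t}$ is a positive local martingale. Let $T$ be the first record time. Outside an event of probability $2e^{-\Lambda}$,
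$$\inf_tU_t\ge Q(0)-\Lambda,\qquad\inf_{t\ge T}U_t\ge U_T-\Lambda.\tag{4.4}$$

*Step 2: the curve avoids the balls $B(y_k,4\delta R)$.* The function $\mathfrak h_t=\operatorname{Im}\Psi_t$ is bounded and harmonic in $D^t$, with values $0$ and $\pi$ on the two sides of the curve. Let $h$ be the maximum of $|\varphi|$ on the semicircle. Then $h$ is of order $R^r$, and $|\mathfrak h_0(z_k)|=((1-\delta)^r+o(1))h$.

When the curve first hits the ball, it has crossed the half-annulus around $y_k$ with radii $4\delta R$ and $8\delta R$. Its harmonic measure from $z_k$ is then at least an absolute constant $c_0>0$. At that time, $|\mathfrak h_t(z_k)|\le(1-c_0+o(1))h$.

Choose $\delta$ so that $(1-\delta)^r>1-c_0/2$. Hitting the ball then forces the local martingale $\mathfrak h_t(z_k)$ to move by $cR^r$. Its quadratic variation is the decrease of the logarithmic conformal radius at $z_k$, which is bounded up to that time. So the ball is hit with probability at most $Ce^{-cR^{2r}}$, and we exclude this event.

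*Step 3: comparison of $U_t$ with $Q$ at the tip.* Let $d=R^{-2r-3}$, and let $\mathcal N$ be the set of points of $(d/10)\mathbb Z^2$ in $D$ with $|z|\le(1-\delta/4)R$. Call a time $t$ *exposed* if $|\eta^R(t)|\le(1-\delta/2)R$ and there is a point $z\in\mathcal N$ such that:

- a segment in $D^t$ of length at most $d$ joins $z$ to $\eta^R(t)$;
- a Harnack chain of at most $A\log R$ discs in $D^t$ joins $z$ to $z_k$.

The constant $A$ depends only on $r$ and $\delta$, and is taken large enough for Step 4. We claim that, outside a negligible event,
$$U_t=Q(\eta^R(t))+O(\Lambda)\qquad\text{at all exposed times.}\tag{4.5}$$

By Step 2, the hull in the uniformized picture has radius $O(R)$, so $|Z_t|\le CR$ on $\mathcal N$. Comparison with the Poisson kernel of $D\cap B(y_k,4\delta R)$ gives $\operatorname{Im}G_t(z_k)\ge cR$. By Harnack's inequality, the point $z$ of an exposed time satisfies $\operatorname{Im}Z_t\ge R^{-A'}$, for a constant $A'$. In particular, $\log Z_t=O(\log R)$.

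By (4.3), the real and imaginary parts of $\Psi_t(z)$ have quadratic variation at most
$$4\int_0^t|Z_u|^{-2}\,du=2\log\frac{\operatorname{Im}Z_0}{\operatorname{Im}Z_t}.$$
This is $O(\log R)$ as long as $\operatorname{Im}Z_t\ge R^{-A'}$. Take a union bound over the polynomially many points of $\mathcal N$. Outside an event of probability $R^Ce^{-c\log^3R}$, we get $|\Psi_t(z)-\Psi_0(z)|\le\Lambda$ for all $z\in\mathcal N$ and all such $t$. Moreover, $\Psi_0(z)=Q(\eta^R(t))+O(\log R)$ at an exposed time, by (3.3).

The extremal distance in $D^t$ between the short segment and the semicircle is at least $\frac1{2\pi}\log(1/d)$. The image of the segment joins $W_t$ to $G_t(z)$, and the image of the semicircle contains a real half-line from $V^i_t$ to infinity. After reflection, Teichmüller's modulus theorem gives $|Z_t|\le Cd^{1/2}|W_t-V_t^i|$ for each $i$. Therefore
$$\Psi_t(z)-\log Z_t-U_t=\sum_i\sigma_i\log\Big(1+\frac{Z_t}{W_t-V^i_t}\Big)=O(R^rd^{1/2})=O(1).$$
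Together, these estimates prove (4.5).

*Step 4: the curve cannot change direction.* At a record time, the curve has not entered the region where $|f|$ is larger, and this region is nearly a half-annulus. So record times are exposed for every $k$.

At such a time, $|Q(\eta^R(t))|\ge c\rho^r$, which is much larger than $\Lambda$. By (4.4) and (4.5), $Q(\eta^R(t))$ has argument $o(1)$, and $U_t\ge c\rho^r$. Thus $\arg\eta^R(t)$ is within $o(1)$ of a sink. By (4.4) again, for every $k$,
$$U_t\ge c\rho^r/2\qquad\text{for all }t\ge T.\tag{4.6}$$

Consider the closed discs with centre $ue^{\mathrm i\vartheta_k}$ and radius $\delta u+1$, for $0\le u\le(1-2\delta)R$. Let $u_*$ be the largest $u$ for which the disc meets $\eta^R[0,T]\cup\mathbb R$. Let $\Gamma_k$ be the union of the discs with $u\ge u_*$ and the ball $B(y_k,4\delta R)$.

Suppose that the curve hits $\Gamma_k$ after time $T$. By Step 2, it first does so on one of the discs. The interior of $\Gamma_k$ is then still disjoint from the curve. The radii grow linearly, so this time is exposed. By (4.5) and (4.6), $Q$ at the tip is large and has argument $o(1)$. But at the points of $\Gamma_k$ where $|Q|$ is large, its argument is within $O(r\delta)+o(1)$ of $\pm\pi/2$. For small $\delta$ this is a contradiction. Hence no $\Gamma_k$ is hit after time $T$.

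The set $\Gamma_k$ contains a crosscut of $D^T$ that separates the two arcs into which $y_k$ divides the semicircle. At a record time $t$, the outward radial segment from the tip lies in $D^t$ and avoids $\Gamma_k$. So all these segments, and the curve itself, end between the same consecutive points among $R,y_0,\dots,y_{r-1},-R$. This arc contains only one Stokes direction $\theta$. By Step 2, the endpoint of the curve is at distance at least $4\delta R$ from every $y_k$, so it lies in the block of $\theta$. ∎

*Proof of Theorem 1.3.* Apply Lemmas 4.1 and 4.2 with $\rho=2^n$. With probability $1-O(2^{-n})$, there is a sink $\theta_n$ such that
$$\arg\eta(T_{\rho'})=\theta_n+o(1)\qquad\text{for all }\rho'\in[2^n,2^{n+1}],$$
and the coupled curve $\eta^R$ ends in the block of $\theta_n$.

By the Borel–Cantelli lemma, the displayed property holds almost surely for all large $n$. Consecutive intervals share an endpoint, so $\theta_n$ is eventually constant. Hence $\Theta$ exists, and $\mathbb P[\Theta=\theta]$ is the limit of the probability that $\eta^R$ ends in the block of $\theta$. By Theorem 1.1, this limit is (1.4). ∎

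### 4.3 Proof of Theorem 1.4

(1) By (4.1), $Q_t'(w)=w^2-\lambda-2t$. Put $u=\lambda+2t$ and $p_u=-W_t$. Since $\kappa/2=4/\beta$, equation (1.1) becomes
$$dp_u=\frac2{\sqrt\beta}\,d\tilde B_u+(u-p_u^2)\,du,\qquad p_\lambda=-x,$$
for a standard Brownian motion $\tilde B$. This is the Riccati diffusion of the stochastic Airy operator [RRV11]. By [BV13, Theorem 1.7], it almost surely either explodes to $-\infty$ in finite time or satisfies $p_u\sim\sqrt u$. The second event has probability $F_{\beta,-x}(\lambda)$, which tends to $F_\beta(\lambda)$ as $x\to-\infty$.

If explosion occurs at Loewner time $T$, then $W\to+\infty$ and the hull lies in $\{\operatorname{Im}z\le2\sqrt T\}$. Otherwise, $t^{-1/2}W_{ts}\to-\sqrt{2s}$ uniformly in $s\in[0,1]$. The limit drives a straight slit at angle $2\pi/3$ [KNK04], and uniform convergence of driving functions implies Carathéodory convergence.

(2) Let $Z_t=g_t(\mathrm iy)-W_t$ and $\theta_t=\arg Z_t$. Itô's formula gives
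$$d\theta_t=(\kappa-4)\frac{\operatorname{Re}Z_t\operatorname{Im}Z_t}{|Z_t|^4}\,dt+\frac{\operatorname{Im}Z_t}{|Z_t|^2}\,dW_t.$$
The force point cancels the first term. In the time $u=\kappa\int_0^t|Z_s|^{-2}ds$, we have $\operatorname{Im}Z=ye^{-2u/\kappa}$, and $\alpha=2\theta$ satisfies
$$d\alpha_u=2\mu y\,\frac\beta4e^{-\beta u/4}\,du+2\sin(\alpha_u/2)\,d\tilde B_u.\tag{4.7}$$
This is the stochastic sine equation. For its solution $\alpha^0$ started at $0$, the variable $\alpha^0_\infty/2\pi$ has the law of the number of points of $\mathrm{Sine}_\beta$ in $[0,2\mu y]$ [VV09].

Any solution of (4.7) started in $[0,2\pi)$ is nonnegative and has a drift of finite total mass. It therefore converges, and its quadratic variation is finite, so the limit lies in $2\pi\mathbb Z$. Once it has reached a multiple of $2\pi$, it stays above that level.

Since $dt=\kappa^{-1}(\operatorname{Im}Z)^2\sin^{-2}\theta\,du$, the Loewner evolution corresponds to all $u$ before $\alpha$ first reaches $2\pi$, which may never happen. The curve thus passes to the left of $\mathrm iy$ exactly when $\alpha_\infty=0$.

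Drive $\alpha$ and $\alpha^0$ by the same Brownian motion. Their difference is a nonnegative local martingale started at $2\arg(\mathrm iy-x)$. By Fatou's lemma,
$$\mathbb P[\alpha_\infty\ne\alpha_\infty^0]\le\arg(\mathrm iy-x)/\pi,$$
which tends to zero as $x\to-\infty$. ∎

### 4.4 Singularities in the bulk

The setting of [DKP26] also allows irregular singularities inside the domain, which we have not treated. The domain $D_\varepsilon$ is then multiply connected, and the laminations include closed loops, so Lemma 3.1 would need an extension with monodromy. We also do not know an analogue of (1.4) for $\kappa\neq4$ in arbitrary rank.

## References

[BC21] M. Basok, D. Chelkak. Tau-functions à la Dubédat and probabilities of cylindrical events for double-dimers and CLE(4). *J. Eur. Math. Soc.* 23, 2021.

[BeC12] M. Bertola, M. Cafasso. The transition between the gap probabilities from the Pearcey to the Airy process: a Riemann–Hilbert approach. *Int. Math. Res. Not.*, 2012.

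[BOO00] A. Borodin, A. Okounkov, G. Olshanski. Asymptotics of Plancherel measures for symmetric groups. *J. Amer. Math. Soc.* 13, 2000.

[BV13] A. Bloemendal, B. Virág. Limits of spiked random matrices I. *Probab. Theory Related Fields* 156, 2013.

[BW23] T. Bai, Y. Wan. On the crossing estimates of simple conformal loop ensembles. *Int. Math. Res. Not.*, 2023.

[CL12] G. Cerulli Irelli, D. Labardini-Fragoso. Quivers with potentials associated to triangulated surfaces, Part III. *Compos. Math.* 148, 2012.

[CLT20] I. Coman, P. Longhi, J. Teschner. From quantum curves to topological string partition functions II. arXiv:2004.04585.

[CMR17] L. Chekhov, M. Mazzocco, V. Rubtsov. Algebras of quantum monodromy data and decorated character varieties. arXiv:1705.01447.

[DKP26] H. Desiraju, A. Korzhenkova, E. Peltola. Irregular SLE₄ martingales and isomonodromic deformations. arXiv:2605.13802.

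[Dub09] J. Dubédat. SLE and the free field: partition functions and couplings. *J. Amer. Math. Soc.* 22, 2009.

[Dub19] J. Dubédat. Double dimers, conformal loop ensembles and isomonodromic deformations. *J. Eur. Math. Soc.* 21, 2019.

[FG06] V. Fock, A. Goncharov. Moduli spaces of local systems and higher Teichmüller theory. *Publ. Math. IHÉS* 103, 2006.

[HLW26] C. Huang, M. Liu, H. Wu. Gaussian free field in annulus: BPZ equations and crossing probabilities for level lines. arXiv:2607.27786.

[IIKS90] A. Its, A. Izergin, V. Korepin, N. Slavnov. Differential equations for quantum correlation functions. *Int. J. Mod. Phys. B* 4, 1990.

[JMU81] M. Jimbo, T. Miwa, K. Ueno. Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I. *Phys. D* 2, 1981.

[Joh01] K. Johansson. Discrete orthogonal polynomial ensembles and the Plancherel measure. *Ann. of Math.* 153, 2001.

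[Ken14] R. Kenyon. Conformal invariance of loops in the double-dimer model. *Comm. Math. Phys.* 326, 2014.

[KNK04] W. Kager, B. Nienhuis, L. Kadanoff. Exact solutions for Loewner evolutions. *J. Stat. Phys.* 115, 2004.

[KPS26] A. Karrila, E. Peltola, L. Schoug. Level lines of the Gaussian free field and c = 1 degenerate conformal blocks. arXiv:2606.22228.

[LLW26] M. Liu, T. Lupu, H. Wu. Gaussian free field with logarithmic singularities and reduced Green's energy. arXiv:2610.07272.

[LW21] M. Liu, H. Wu. Scaling limits of crossing probabilities in metric graph GFF. *Electron. J. Probab.* 26, 2021.

[MS16] J. Miller, S. Sheffield. Imaginary geometry I: interacting SLEs. *Probab. Theory Related Fields* 164, 2016.

[PW19] E. Peltola, H. Wu. Global and local multiple SLEs for κ ≤ 4 and connection probabilities for level lines of GFF. *Comm. Math. Phys.* 366, 2019.

[RRV11] J. Ramírez, B. Rider, B. Virág. Beta ensembles, stochastic Airy spectrum, and a diffusion. *J. Amer. Math. Soc.* 24, 2011.

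[Rum15] I. Rumanov. Beta ensembles, quantum Painlevé equations and isomonodromy systems. *Contemp. Math.* 651, 2015.

[SS13] O. Schramm, S. Sheffield. A contour line of the continuum Gaussian free field. *Probab. Theory Related Fields* 157, 2013.

[TW94] C. Tracy, H. Widom. Level-spacing distributions and the Airy kernel. *Comm. Math. Phys.* 159, 1994.

[VV09] B. Valkó, B. Virág. Continuum limits of random matrices and the Brownian carousel. *Invent. Math.* 177, 2009.

[WW17] M. Wang, H. Wu. Level lines of Gaussian free field I: zero-boundary GFF. *Stochastic Process. Appl.* 127, 2017.
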